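\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\hG}{\widehat G}

\title{Long-range order for proper $4$-colorings of $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Color the cubic lattice $\Z^3$ with four colors, uniformly at random subject to neighbors receiving different colors. Does the coloring tell the even and odd sublattices apart? Banavar, Grest and Jasnow predicted in 1980 that it does, but proofs of such ordering have required high dimension. We prove that proper $4$-colorings of $\Z^3$ have long-range order. There are at least six ergodic maximal-entropy Gibbs states, and at low positive temperature every ergodic Gibbs state of the $4$-state Potts antiferromagnet is ordered. Four is expected to be the largest number of colors which order on $\Z^3$, and we show that color symmetry is unbroken with six or more. The proof combines a weighted infrared inequality with a correlation inequality for the unit cube. In every dimension $d\ge3$, the methods decide whether color symmetry is broken for all numbers of colors except $2d-1$.
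\end{abstract}

\maketitle

\section{Introduction and results}

Suppose that each vertex of $\Z^3$ receives one of four colors, that no two neighbors receive the same color, and that all such \emph{proper} colorings are equally likely. Is the result ordered over long distances? There is a mechanism which favors order. If some colors retreat to the even sublattice and the others to the odd sublattice, then many constraints hold automatically, and more freedom is left for the remaining choices. Peled and Spinka~\cite{PS} proved that this mechanism prevails for $q$ colors on $\Z^d$ when $d\ge Cq^{10}\log^2q$. Their proof shows that deviations from a perfect pattern are rare, and in three dimensions it has no small parameter to work with. Nevertheless, Banavar, Grest and Jasnow~\cite{BGJ} predicted that four colors order on $\Z^3$, and simulations~\cite{YO} indicate that four is the largest number which does. Our main result is that four colors do order.

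We need some terminology. The \emph{antiferromagnetic $q$-state Potts model} at inverse temperature $\beta\in(0,\infty]$ concerns functions $f\colon\Z^d\to[q]:=\{1,\dots,q\}$. It gives an edge $\{u,v\}$ the weight $W(f(u),f(v))$, where $W(a,b):=1$ for $a\ne b$ and $W(a,a):=e^{-\beta}$. In a \emph{Gibbs state}, the conditional law of $f$ on any finite set, given its other values, is proportional to the product of the weights of the edges meeting the set. Uniform proper colorings are the case $\beta=\infty$, in which Gibbs states are required to be supported on proper colorings.

A measure is \emph{periodic} if it is invariant under a finite-index group of translations. It is \emph{even-invariant} if it is invariant under translations by even vectors, and \emph{ergodic} will always mean even-invariant and ergodic for these translations. A \emph{maximal-entropy Gibbs state} is a periodic measure on proper colorings with the largest possible entropy per vertex; such a measure is automatically a Gibbs state. For even-invariant $\mu$, we measure order by
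\[
M_a(\mu):=\mu(f(u)=a)-\mu(f(v)=a)\quad(u\text{ even},\ v\text{ odd}),\qquad \|M(\mu)\|^2:=\sum_{a\in[q]}M_a(\mu)^2 .
\]
If $\mu$ is invariant under permutations of the colors, then $M(\mu)=0$.

\begin{thm}\label{thm:main}
Proper $4$-colorings of $\Z^3$ have a maximal-entropy Gibbs state $\mu$ which is invariant under all parity-preserving automorphisms of $\Z^3$ and satisfies
\begin{equation}\label{eq:main}
\|M(\mu)\|^2\ge0.009 .
\end{equation}
Consequently, there are at least six distinct ergodic maximal-entropy Gibbs states.
\end{thm}

Six is the predicted number of phases, one for each choice of two colors to favor the even sublattice. Our second result shows that the order survives at positive temperature, where it is present in every ergodic state.

\begin{thm}\label{thm:temp}
There exists $\beta_0<\infty$ such that the following holds for the antiferromagnetic $4$-state Potts model on $\Z^3$ whenever $\beta_0\le\beta<\infty$. Every periodic Gibbs state is invariant under all parity-preserving automorphisms, and every ergodic Gibbs state satisfies~\eqref{eq:main}.
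\end{thm}

The third result places these theorems in the full range of parameters.

\begin{thm}\label{thm:all}
Let $d\ge3$.
\begin{enumerate}
\item[(a)] If $3\le q\le2d-2$, then Theorems~\ref{thm:main} and~\ref{thm:temp} hold for $q$ colors on $\Z^d$, with a positive constant depending on $q$ and $d$ in place of $0.009$.
\item[(b)] If $q\ge2d$, then every maximal-entropy Gibbs state for proper $q$-colorings of $\Z^d$ is invariant under all permutations of the colors.
\end{enumerate}
\end{thm}

On $\Z^3$, color symmetry is thus broken for $q\le4$ and unbroken for $q\ge6$. In each dimension only $q=2d-1$ is left undecided, so the values of $q$ for which the symmetry is broken form an interval. For symmetry breaking, this answers the question on monotonicity in $q$ raised in~\cite{PS}. The case $(q,d)=(4,3)$ is by far the most delicate part of Theorem~\ref{thm:all}(a), for a reason explained next.

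\subsection{General two-point functions}
One ingredient of the proof does not involve colorings. A \emph{mirror} is a hyperplane $\{x:\alpha\cdot x=n\}$ with $n\in\Z$ and $\alpha$ of the form $e_i$ or $e_i\pm e_j$, $i\ne j$. Call $G\colon\Z^d\to\R$ \emph{admissible} if it is positive definite, is invariant under permutations and sign changes of the coordinates, and satisfies
\begin{equation}\label{eq:adm}
\sum_{x,y}h(x)h(y)G(x-\theta y)\ge0
\end{equation}
whenever $\theta$ is the reflection in a mirror through the origin and $h$ is a real, finitely supported function on one closed side of that mirror. Write $G(x)=\int e^{ik\cdot x}\,d\hG(k)$, with $\hG$ a finite measure on $\T^d:=(\R/2\pi\Z)^d$. Let $dk$ be normalized Haar measure and put $J(k):=\frac1d\sum_j\cos k_j$.

\begin{thm}[weighted infrared inequality]\label{thm:IR}
Let $d\ge3$, let $G$ be admissible, let $\varepsilon\in[0,1]$, and set $w(k):=\prod_{j=1}^d(1+\varepsilon\cos k_j)$. Then
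\begin{equation}\label{eq:IR}
\int_{k\ne0}w\,d\hG\ \le\ \Big(\int\frac{w}{1-J}\,dk\Big)\int w\,(1-J)\,d\hG .
\end{equation}
\end{thm}

If~\eqref{eq:IR} fails when the point $k=0$ is included on the left, then $\hG$ has an atom there, which signifies long-range order. With $\varepsilon=0$, this happens when the correlation of neighboring spins exceeds the return probability of simple random walk. For proper $q$-colorings that correlation, with its sign reversed, is $\frac1{q-1}$. This suffices for every case of Theorem~\ref{thm:all}(a) except $(q,d)=(4,3)$, since $\frac13$ is smaller than P\'olya's constant $0.3405\ldots$. No argument using only admissibility and the nearest-neighbor correlation can treat that case: the Green function of $\Z^3$, normalized and with a little extra mass at the origin, is admissible, has neighbor correlation $\frac13$, and tends to zero. We therefore take $\varepsilon=1$, which leads to a question about opposite faces of a unit cube, and we answer that question using the hard constraint in a nonlinear way.

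\subsection{Discussion and background}
The ordered phase predicted in~\cite{BGJ} for $q=3,4$ on $\Z^3$ is known as the broken-sublattice-symmetry phase. It was proposed in response to Berker and Kadanoff~\cite{BK}, who had suggested a phase with algebraic decay of correlations. Koteck\'y~\cite{K} gave further arguments for the case $q=3$, which became known as his conjecture. Yamaguchi and Okabe~\cite{YO} found numerically that on $\Z^3$ the transition temperature is positive for $q=3,4$, that it drops to zero for $q=5$, and that there is no order for $q=6$.

The rigorous results on order that we know of are as follows.
\begin{itemize}
\item Peled~\cite{P} and Galvin, Kahn, Randall and Sorkin~\cite{GKRS} treated $3$-colorings in high dimensions, and Feldheim and Spinka~\cite{FS} extended this to low positive temperature.
\item Peled and Spinka~\cite{PS} treated all $q$ in high dimensions. In their regime they also classified the maximal-entropy Gibbs states.
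\item Koteck\'y, Sokal and Swart~\cite{KSS} proved order for three colors on certain planar lattices whose two sublattices are inequivalent.
\item For the related hard-core model, Hadas and Peled~\cite{HP} recently combined entropy methods with reflection positivity to locate the transition on $\Z^d$ up to a factor of order $\log d$.
\end{itemize}
None of these gives order for colorings of $\Z^3$ with any $q\ge3$. In the other direction, the Gibbs state is unique when $q$ exceeds approximately $3.53d$~\cite{GMP}.

The standard non-perturbative tool in three dimensions is the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}. It uses reflections through edges, and these are not positive for the Potts antiferromagnet with $q\ge3$. Reflections through vertices are positive for all nearest-neighbor interactions~\cite[Chapter~17]{G}. Diagonal mirrors appear in the work of Messager and Miracle-Sol\'e~\cite{MMS}. Aizenman and Duminil-Copin~\cite{ADC} used spectral representations in coordinate and diagonal directions for the Ising model, and Qiu~\cite{Q} has used both families of mirrors to study rotational invariance of two-point functions. Our proof of Theorem~\ref{thm:IR} is in this tradition.

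Settling a borderline case by combining an infrared bound with local correlation inequalities goes back to Kennedy, Lieb and Shastry~\cite{KLS}; see~\cite{CWNSK} for a recent instance. The folding in Section~\ref{sec:gibbs} is related to the conditionally independent couplings in Szegedy's work on Sidorenko's conjecture~\cite{Sz}. Swapping two-colored components, used for Theorem~\ref{thm:all}(b), is the basis of the Wang--Swendsen--Koteck\'y algorithm~\cite{WSK}.

Our results leave the following questions open.
\begin{enumerate}
\item We prove that order exists, but do not identify its type. Are there exactly six ergodic states on $\Z^3$, each splitting the four colors into two pairs?
\item The state in Theorem~\ref{thm:main} is a limit of positive-temperature states. Is every ergodic maximal-entropy Gibbs state ordered? Do the pattern boundary conditions of~\cite{PS} produce order on $\Z^3$?
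\item What happens for five colors on $\Z^3$? Is the Gibbs state unique, and not only color-symmetric, for six colors?
\end{enumerate}

\subsection{Organization}
Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:steps} states two propositions, and deduces Theorems~\ref{thm:main}, \ref{thm:temp} and~\ref{thm:all}(a) from them and Theorem~\ref{thm:IR}. Section~\ref{sec:cube} proves the inequality for the cube, and Section~\ref{sec:IR} proves Theorem~\ref{thm:IR}. Section~\ref{sec:gibbs} proves reflection positivity of Gibbs states and Theorem~\ref{thm:all}(b).

\section{Overview of proof}\label{sec:overview}

\subsection{A toy scenario}
Sum a random field over each of two opposite faces of a unit cube in $\Z^3$, and let $r$ be the correlation between the two sums. For the Gaussian free field, \eqref{eq:IR} is an equality and $r=\frac12$. Theorem~\ref{thm:IR} with $\varepsilon=1$ implies that a reflection positive field without long-range order cannot do much better: it has $r<0.5372$. We represent the four colors by the vertices of a regular tetrahedron, reverse the signs on the odd sublattice, and show that
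\[
r\ge\tfrac{13}{24}=0.5416\ldots .
\]

\subsection{The cube}
A vertex $z$ next to a diagonal mirror has two neighbors on the mirror. Two colors remain available to $z$ if these neighbors disagree, and three if they agree. The average $\Phi$ of the available spins is therefore a nonlinear function of the two neighbors. We apply reflection positivity to the spin at $z$, after subtracting $\Phi$ and a linear combination of six spins on the mirror. Although $\Phi$ is nonlinear, properness allows every term of the resulting square to be expressed through two-point functions. This gives $r\ge\frac{13}{24}$.

\subsection{The infrared inequality}
We average the measure $(1-J)^2\hG$ against product densities whose factors belong to a one-parameter exponential family, and prove that the average is a convex function of the mean of that family. Terms of the second derivative which involve one coordinate are controlled by coordinate mirrors. Terms which involve two coordinates are controlled by diagonal mirrors. Integrating over the family gives~\eqref{eq:IR}.

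\subsection{Reflection positive states}
We need one measure which is reflection positive in all mirrors. The usual torus does not provide this, as a diagonal mirror does not cut it in two. Instead we fold a periodic Gibbs state back and forth across a slab. Folding does not lower the entropy, so the folded measure is again a Gibbs state. At positive temperature a Gibbs state is determined by two adjacent layers, from which we deduce that folding changes nothing. We then let $\beta\to\infty$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy}\label{sec:entropy}
For periodic $\mu$, let $h(\mu)$ be its entropy per vertex and $e(\mu)$ its expected number of monochromatic edges per vertex. We use the following standard facts; see~\cite[Chapters~14 and~15]{G} and~\cite[Chapters~3 and~4]{R}.
\begin{itemize}
\item The function $h$ is affine, and is upper semicontinuous on the measures invariant under a fixed finite-index group of translations.
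\item For any translation-invariant total order $\prec$ on $\Z^d$, the entropy $h(\mu)$ is the average of $\Ent_\mu(f(x)\mid f(y):y\prec x)$ over $x$ in a period cell.
\item For $\beta<\infty$, a periodic measure is a Gibbs state if and only if it maximizes $h-\beta e$ among periodic measures. Such states exist, and the ergodic components of an even-invariant Gibbs state are Gibbs states.
\item A periodic measure which maximizes $h$ among periodic measures on proper colorings is a Gibbs state for $\beta=\infty$. If it is even-invariant, then almost all its ergodic components also have maximal entropy.
\end{itemize}

\subsection{Mirrors and the two-point function}\label{sec:twopoint}
The reflection $\theta$ in a mirror is a parity-preserving automorphism of $\Z^d$, and no edge joins the two open sides of the mirror. These reflections generate all parity-preserving automorphisms. A measure is \emph{reflection positive} in the mirror if it is $\theta$-invariant and the form
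\[
\langle F,F'\rangle:=\E\big[F\cdot(F'\circ\theta)\big]
\]
is positive semidefinite on local functions of one closed side. The same then holds for vector-valued functions. A measure is \emph{mirror positive} if it is reflection positive in every mirror. This property passes to weak limits.

Let $s_1,\dots,s_q\in\R^{q-1}$ be unit vectors with $s_a\cdot s_b=-\frac1{q-1}$ for $a\ne b$, so that $\sum_as_a=0$, and put $\sigma_v:=s_{f(v)}$. For mirror positive $\mu$, let $\bar\mu$ be the average of $\mu$ and its translate by $e_1$. It is mirror positive and invariant under all automorphisms. Define
\[
G_\mu(x):=(-1)^{|x|}\,\E_{\bar\mu}[\sigma_0\cdot\sigma_x],\qquad |x|:=\textstyle\sum_j|x_j| .
\]
This is the two-point function of the field $(-1)^{|v|}\sigma_v$, and it is admissible. The mass $\hG_\mu(\{0\})$ is the limiting mean square of the averages of this field over large boxes. If $\mu$ is ergodic, these averages converge under $\mu$ to $\frac12\sum_aM_a(\mu)s_a$. As $\sum_aM_a(\mu)=0$, we obtain
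\begin{equation}\label{eq:atom}
\hG_\mu(\{0\})=\frac{q}{4(q-1)}\|M(\mu)\|^2 .
\end{equation}

\subsection{The Green function}
Let $g(x):=\int e^{ik\cdot x}(1-J)^{-1}dk$ be the Green function of simple random walk on $\Z^d$, and let $g_d:=g(0)$. In three dimensions, $g_3=1.516386\ldots$~\cite{W}, $g(1,0,0)=g_3-1$, and by~\cite{GB},
\[
g(1,1,0)=\frac{5g_3}{12}-\frac{9}{2\pi^2g_3}=0.33114\ldots,\qquad
g(1,1,1)=\frac{27}{4\pi^2g_3}-\frac{g_3}{8}=0.26147\ldots .
\]
The only numerical input to Theorems~\ref{thm:main} and~\ref{thm:temp} is the resulting bound
\begin{equation}\label{eq:gamma}
\gamma:=\sum_{x\in\{0,1\}^3}g(x)=4.3204\ldots<4.321 .
\end{equation}
The next lemma is used only for Theorem~\ref{thm:all}(a). It relies on the value $g_4=1.2394\ldots$~\cite{Mo}.

\begin{lemma}\label{lem:green}
For every $d\ge4$ we have $(d-2)(g_d-1)<\frac12$.
\end{lemma}
\begin{proof}
Let $I_0$ be the modified Bessel function, and set $m:=I_0'/I_0$, $y:=1/(1-m)$ and $\psi:=t-\log I_0(t)$. Then $m'=1-m^2-m/t$ and $d\psi/dt=1-m$, so that $dy/d\psi=y^3m'$ and
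\[
g_d=d\int_0^\infty e^{-d\psi}\,dt=d\int_0^\infty e^{-d\psi}y\,d\psi .
\]
Integration by parts gives
\begin{equation}\label{eq:kappa}
(d-2)(g_d-1)-\tfrac12=d\int_0^\infty e^{-d\psi}\kappa\,d\psi,\qquad \kappa:=y^3m'-2y+\tfrac32 .
\end{equation}
Since $(1-m)^3\kappa=\frac12(1-m)(1+3m^2)-m/t$, the sign of $\kappa$ is that of $t-T(m)$, where $T(m):=2m/((1-m)(1+3m^2))$. It is negative for small $t>0$, as $t=2m+O(m^3)$. At a zero of $\kappa$ we have $m'=\frac12(1-m)^2(1+3m)$, so the derivative of $t-T$ with respect to $m$ has the sign of
\[
(1+3m^2)^2-(1+3m)(1-3m^2+6m^3)=3m(3m-1)(1-m^2).
\]
Hence $\kappa$ has no zero with $0<m<\frac13$, and all later sign changes are from negative to positive. If $\kappa$ is never positive, we are done. Otherwise it changes sign once, at $\psi=\psi_*$ say, and $\int e^{-d(\psi-\psi_*)}\kappa\,d\psi$ is non-increasing in $d$. This integral is negative for $d=4$, by~\eqref{eq:kappa} and $g_4<\frac54$.
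\end{proof}

\section{Main steps of proof}\label{sec:steps}

The first proposition supplies the measures to which Theorem~\ref{thm:IR} is applied. It is proved in Section~\ref{sec:gibbs}.

\begin{prop}\label{prop:RP}
For all $q,d\ge2$ and $0<\beta<\infty$, every periodic Gibbs state is mirror positive.
\end{prop}

For a mirror positive measure $\mu$ on $[4]^{\Z^3}$ and $n\ge0$, define
\[
C_n=C_n(\mu):=G_\mu(n,0,0)+2G_\mu(n,1,0)+G_\mu(n,1,1).
\]
If $F_n$ is the sum of $(-1)^{|v|}\sigma_v$ over the square $\{n\}\times\{0,1\}^2$, then $4C_n=\E_{\bar\mu}[F_0\cdot F_n]$. The second proposition, proved in Section~\ref{sec:cube}, is the step specific to four colors in three dimensions.

\begin{prop}[cube inequality]\label{prop:cube}
If $\mu$ is mirror positive and supported on proper $4$-colorings of $\Z^3$, then
\[
C_0\ge\tfrac53,\qquad C_1\ge\tfrac{13}{24}\,C_0,\qquad C_2\ge\big(\tfrac{13}{24}\big)^2C_0 .
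\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:temp}]
Invariance follows from Proposition~\ref{prop:RP}. Let $\mu$ be an ergodic Gibbs state at some $\beta<\infty$, and apply Theorem~\ref{thm:IR} to $G=G_\mu$ with $\varepsilon=1$. We have $w(0)=8$, $\int w(1-J)^{-1}dk=\gamma$ and
\[
C_n=\int\cos(nk_1)(1+\cos k_2)(1+\cos k_3)\,d\hG .
\]
Thus $\int w\,d\hG=C_0+C_1$ and, by symmetry among the coordinates,
\[
\int w\,(1-J)\,d\hG=\int w\,(1-\cos k_1)\,d\hG=\tfrac12(C_0-C_2).
\]
Together with~\eqref{eq:atom}, the theorem gives
\begin{equation}\label{eq:D}
\tfrac83\|M(\mu)\|^2\ \ge\ D(\mu):=C_0+C_1-\tfrac\gamma2(C_0-C_2).
\end{equation}
If $\nu$ is mirror positive and supported on proper colorings, then Proposition~\ref{prop:cube} and~\eqref{eq:gamma} yield
\begin{equation}\label{eq:Dpos}
D(\nu)\ \ge\ C_0\big(1+\tfrac{13}{24}\big)\big(1-\tfrac\gamma2\cdot\tfrac{11}{24}\big)\ \ge\ \tfrac53\cdot\tfrac{37}{24}\cdot\big(1-\tfrac{11}{48}\cdot4.321\big)\ >\ 0.025 .
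\end{equation}

Suppose that the theorem fails. Then there are $\beta_n\to\infty$ and ergodic Gibbs states $\mu_n$ at $\beta_n$ with $\|M(\mu_n)\|^2<0.009$, whence $D(\mu_n)<0.024$. Let $h_*\ge0$ be the maximal entropy of proper colorings. The variational principle gives
\begin{equation}\label{eq:var}
h(\mu_n)-\beta_ne(\mu_n)\ge h_* ,
\end{equation}
so that $e(\mu_n)\to0$. A subsequential limit $\nu$ of $(\mu_n)$ is therefore mirror positive and supported on proper colorings. As $D$ is continuous, $D(\nu)\le0.024$, contradicting~\eqref{eq:Dpos}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take ergodic Gibbs states $\mu_n$ at inverse temperatures $\beta_n\to\infty$, and let $\mu$ be a subsequential limit. By Theorem~\ref{thm:temp}, $\mu$ has the stated invariance and satisfies~\eqref{eq:main}. By~\eqref{eq:var} and upper semicontinuity, it is supported on proper colorings and $h(\mu)\ge h_*$. Hence it is a maximal-entropy Gibbs state.

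Some ergodic component of $\mu$ has maximal entropy and $M\ne0$. Permuting the colors permutes the entries of $M$, and translating by $e_1$ changes its sign. For $q\ge3$, a non-zero vector in $\R^q$ with zero sum has at least six images under these operations. Indeed, it has $2q$ images if $q-1$ of its entries are equal, and at least six distinct permutations otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}(a)]
The case $(q,d)=(4,3)$ has been proved. In the other cases $g_d<\frac{q-1}{q-2}$, by Lemma~\ref{lem:green} if $d\ge4$, and since $g_3<2$ if $(q,d)=(3,3)$. Theorem~\ref{thm:IR} with $\varepsilon=0$ replaces~\eqref{eq:D} by
\[
\tfrac{q}{4(q-1)}\|M(\mu)\|^2\ \ge\ 1-g_d\,(1-G_\mu(e_1)).
\]
For measures on proper colorings, the right side equals $1-g_d\frac{q-2}{q-1}>0$. The two preceding proofs now apply unchanged.
\end{proof}

\section{The cube inequality}\label{sec:cube}

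\begin{proof}[Proof of Proposition~\ref{prop:cube}]
All expectations are taken under $\bar\mu$. Write $G_{ijl}:=G_\mu(i,j,l)$, and note that $\sigma_u\cdot\sigma_v=-\frac13$ almost surely for adjacent $u,v$. Thus $G_{100}=\frac13$ and
\begin{equation}\label{eq:C01}
C_0=\tfrac53+G_{110},\qquad C_1=\tfrac13+2G_{110}+G_{111}.
\end{equation}

We work first with the mirror $\{x_1=x_2\}$ and the side $\{x_1\ge x_2\}$. Let $z:=e_1$, so that $\theta z=e_2$. Applying reflection positivity to $\sigma_z$, to $\sigma_z-\sigma_{-e_2}$ and to $\sigma_z-\sigma_{z+2e_3}$ gives, respectively,
\begin{equation}\label{eq:easy}
G_{110}\ge0,\qquad G_{200}\le G_{110},\qquad G_{211}\le G_{110}.
\end{equation}
In particular, $C_0\ge\frac53$.

The neighbors of $z$ on the mirror are $y:=0$ and $y':=e_1+e_2$. Let $\mathcal E$ be the event that $f(y)=f(y')$. Its probability is $p=\frac14(1+3G_{110})$. Let $\Phi$ be the average of $s_a$ over the colors $a\notin\{f(y),f(y')\}$. It equals $-\frac13\sigma_y$ on $\mathcal E$ and $-\frac12(\sigma_y+\sigma_{y'})$ off $\mathcal E$, so
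\begin{equation}\label{eq:Phi}
\Phi=-\tfrac12(\sigma_y+\sigma_{y'})+\tfrac23\1_{\mathcal E}\,\sigma_y .
\end{equation}
Let $N:=\{y\pm e_3,\ y'\pm e_3\}$, a set of four vertices of the mirror, and define
\[
X:=\sigma_z-\Phi,\qquad U:=\sigma_y+\sigma_{y'}+\sum_{v\in N}\sigma_v .
\]
The functions $\Phi$ and $U$ depend only on the mirror, and are thus fixed by $\theta$. We compute the three inner products of $X$ and $U$.

\smallskip
\emph{The term $\langle X,X\rangle$.} Since $f(z)$ is one of the colors averaged in $\Phi$, we have $\sigma_z\cdot\Phi=|\Phi|^2$ almost surely. Moreover, $|\Phi|^2$ equals $\frac19$ on $\mathcal E$ and $\frac13$ off $\mathcal E$. Therefore
\begin{equation}\label{eq:XX}
\langle X,X\rangle=G_{110}-\E|\Phi|^2=G_{110}-\tfrac13+\tfrac29p=\tfrac76G_{110}-\tfrac5{18}.
\end{equation}

\smallskip
\emph{The term $\langle X,U\rangle$.} Both $\sigma_z\cdot\sigma_y$ and $\Phi\cdot\sigma_y$ equal $-\frac13$, so $X\cdot\sigma_y=0$. Likewise $X\cdot\sigma_{y'}=0$. Now let $v=y\pm e_3$. Then $\E[\sigma_z\cdot\sigma_v]=G_{110}$ and $\E[\sigma_{y'}\cdot\sigma_v]=-G_{111}$. As $\sigma_y\cdot\sigma_v=-\frac13$ identically, also on the event $\mathcal E$, formula~\eqref{eq:Phi} gives
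\[
\E[\Phi\cdot\sigma_v]=\tfrac16+\tfrac12G_{111}-\tfrac29p=\tfrac19+\tfrac12G_{111}-\tfrac16G_{110}.
\]
The same holds for $v=y'\pm e_3$, since $\Phi$ is symmetric in $y$ and $y'$. Hence
\begin{equation}\label{eq:XU}
\langle X,U\rangle=4\big(\tfrac76G_{110}-\tfrac12G_{111}-\tfrac19\big).
\end{equation}

\smallskip
\emph{The term $\langle U,U\rangle$.} Up to signs, each vertex of $N$ differs from the other three by $(1,1,0)$, $(0,0,2)$ and $(1,1,2)$. It is adjacent to one of $y,y'$ and differs from the other by $(1,1,1)$. Using~\eqref{eq:easy},
\begin{equation}\label{eq:UU}
\begin{aligned}
\langle U,U\rangle&=2(1+G_{110})-8\big(\tfrac13+G_{111}\big)+4(1+G_{110}+G_{200}+G_{211})\\
&\le\tfrac{10}3+14G_{110}-8G_{111}.
\end{aligned}
\end{equation}

\smallskip
Combining \eqref{eq:XX}, \eqref{eq:XU} and~\eqref{eq:UU}, and then using~\eqref{eq:C01}, we find
\begin{align*}
0\le\langle 11X-U,\,11X-U\rangle&=121\langle X,X\rangle-22\langle X,U\rangle+\langle U,U\rangle\\
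&\le\tfrac12\big(105\,G_{110}+72\,G_{111}-41\big)=\tfrac32\,(24C_1-13C_0).
\end{align*}
This is the second assertion. For the third, use the mirror $\{x_1=0\}$, for which $\langle F_i,F_j\rangle=4C_{i+j}$ when $i,j\in\{0,1\}$. The Cauchy--Schwarz inequality gives $C_2\ge C_1^2/C_0$.
\end{proof}

\section{The weighted infrared inequality}\label{sec:IR}

In this section we prove Theorem~\ref{thm:IR}. Let $\chi:=(1-J)^2\,\hG$. This is a finite measure on $\T^d$, invariant under permutations and sign changes of the coordinates.

\subsection{Two positivity properties}

\begin{lemma}\label{lem:pos}
Let $\varphi$ be a smooth, real, even function on $\T$. Let $\Omega\ge0$ be a continuous function of the coordinates which do not appear as arguments of $\varphi$ below.
\begin{enumerate}
\item[(i)] If $\int\varphi\,dk=0$, then $\int\varphi(k_1)\varphi(k_2)\,\Omega\,d\chi\ge0$.
\item[(ii)] If $\int\varphi(k)\,\xi(\cos k)\,dk\ge0$ for every continuous convex $\xi$ on $[-1,1]$, then $\int\varphi(k_1)\,\Omega\,d\chi\ge0$.
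\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the operator of averaging over the $2d$ neighbors, and put
\[
K(x):=\int e^{ik\cdot x}d\chi=\big((P-1)^2G\big)(x).
\]
Consider a mirror $\{\alpha\cdot x=0\}$ with reflection $\theta$. If $h$ is finitely supported in $\{\alpha\cdot x\ge1\}$, then $(P-1)h$ is supported in $\{\alpha\cdot x\ge0\}$. Since $P$ commutes with $\theta$, applying~\eqref{eq:adm} to $(P-1)h$ gives
\begin{equation}\label{eq:K}
\sum_{x,y}h(x)\overline{h(y)}\,K(x-\theta y)\ge0 .
\end{equation}
Complex $h$ is allowed because the kernel is real and symmetric. By uniform approximation, we may assume that $\Omega(k')=|\sum_z\zeta(z)e^{ik'\cdot z}|^2$ with $\zeta$ finitely supported. Write $\varphi(k)=\sum_{n\ge0}\varphi_n\cos nk$.

(i) Take $\alpha=e_1+e_2$, so that $\theta(n,0,z)=(0,-n,z)$. Let $h$ be supported on the points $(n,0,z)$ with $n\ge1$, and set $h(n,0,z):=h_n\zeta(z)$ with $h_n$ real. Then~\eqref{eq:K} reads
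\[
\sum_{l,n\ge1}h_lh_n\int\cos(lk_1)\cos(nk_2)\,\Omega\,d\chi\ge0 .
\]
As $\varphi_0=0$, the claim follows by letting $(h_n)$ run through the truncations of $(\varphi_n)$.

(ii) Take $\alpha=e_1$ and $h(n,z):=h_n\zeta(z)$ for $n\ge1$. With $v_n:=\int\cos(nk_1)\,\Omega\,d\chi$, inequality~\eqref{eq:K} says that $(v_{l+n})_{l,n\ge1}$ is positive semidefinite. The sequence $(v_n)$ is bounded. By Hamburger's theorem, $v_n=\int\lambda^{n-2}d\eta(\lambda)$ for $n\ge2$, where $\eta$ is a finite positive measure on $[-1,1]$. The hypothesis, applied to affine functions, gives $\varphi_0=\varphi_1=0$. Hence
\[
\int\varphi(k_1)\,\Omega\,d\chi=\int\sum_{n\ge2}\varphi_n\lambda^{n-2}\,d\eta(\lambda).
\]
For $|\lambda|<1$ we have
\[
\sum_{n\ge2}\varphi_n\lambda^n=\int\varphi(k)\,\frac{1-\lambda^2}{1+\lambda^2-2\lambda\cos k}\,dk\ge0,
\]
because the Poisson kernel is convex in $\cos k$. By continuity, $\sum_{n\ge2}\varphi_n\lambda^{n-2}\ge0$ on all of $[-1,1]$.
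\end{proof}

\subsection{A convex function}
For $t\ge0$, let $\rho_t$ be the probability density on $\T$ proportional to $(1+\varepsilon\cos k)e^{t\cos k}$, and let $m(t):=\int\cos k\,\rho_t(k)\,dk$. The derivative $m'(t)$ is the variance of $\cos k$ under $\rho_t$, so $m$ is strictly increasing. Restricting the normalizing integral to $|k|\le t^{-1/2}$ shows that, for $t\ge1$,
\begin{equation}\label{eq:rho}
\rho_t(k)\le C\sqrt t\,e^{-t(1-\cos k)},\qquad\text{and hence}\qquad 1-m(t)\le C/t .
\end{equation}
Here and below, $C$ does not depend on $t$. Define
\[
\Psi(t):=\int\prod_{j=1}^d\rho_t(k_j)\,d\chi,\qquad R(t):=\frac{\Psi(t)}{1-m(t)} .
\]

\begin{lemma}\label{lem:mono}
The function $R$ is non-increasing.
\end{lemma}

\begin{proof}
We use $m\in[m(0),1)$ as the parameter and denote derivatives in $m$ by dots. We first show that $\ddot\Psi\ge0$. We have
\[
\ddot\Psi=\sum_{i}\int\ddot\rho(k_i)\prod_{l\ne i}\rho(k_l)\,d\chi+\sum_{i\ne j}\int\dot\rho(k_i)\dot\rho(k_j)\prod_{l\ne i,j}\rho(k_l)\,d\chi .
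\]
Since $\int\dot\rho\,dk=0$, the terms of the second sum are non-negative by Lemma~\ref{lem:pos}(i).

For the first sum, note that $\dot\rho=(\cos k-m)\rho/m'(t)$. Thus $\ddot\rho=Q(\cos k)\rho$, where $Q$ is a quadratic polynomial with positive leading coefficient. Differentiating $\int\rho\,dk=1$ and $\int\cos k\,\rho\,dk=m$ twice shows that $\ddot\rho$ is orthogonal to $1$ and $\cos k$. Hence $Q$ has two distinct roots in $(-1,1)$. Given a convex $\xi$, let $\ell$ be the affine function agreeing with $\xi$ at these roots. Then $(\xi-\ell)Q\ge0$, and so $\int\xi(\cos k)\ddot\rho\,dk\ge0$. Lemma~\ref{lem:pos}(ii) now shows that the terms of the first sum are non-negative.

Thus $\Psi$ is convex in $m$. If $\Psi\to0$ as $m\to1$, then $-R$ is the slope of the chord from $(m,\Psi)$ to $(1,0)$, which is non-decreasing in $m$, and the lemma follows. For $d=3$, the required limit follows from~\eqref{eq:rho}:
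\[
\Psi(t)\le Ct^{3/2}\sup_k\,(1-J)^2e^{-3t(1-J)}\le Ct^{-1/2}.
\]
For $d\ge4$ we use induction. The restriction of $G$ to $\Z^{d-1}$ is admissible; let $\widetilde\Psi$ be the corresponding function. The induction hypothesis gives $\widetilde\Psi(t)\le C(1-m(t))\le C/t$. Using $(1-J)^2\le\frac1d\sum_j(1-\cos k_j)^2$, symmetry, and the bound $\rho_t(k_d)\le C\sqrt t$, we get
\[
\Psi(t)\le\int(1-\cos k_1)^2\prod_{j=1}^d\rho_t(k_j)\,d\hG\le C\sqrt t\;\widetilde\Psi(t)\le Ct^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IR}]
Put $s:=td$ and $Z(s):=\int we^{-s(1-J)}dk$, so that $\prod_j\rho_t(k_j)=we^{-s(1-J)}/Z(s)$. Then
\[
Z\,(1-m)=\int w\,(1-J)\,e^{-s(1-J)}dk,\qquad Z\,\Psi=\int w\,(1-J)^2e^{-s(1-J)}d\hG .
\]
Let $\pi(ds):=Z\,(1-m)\,ds$ on $[0,\infty)$. By Tonelli's theorem,
\begin{align*}
\int d\pi&=\int w\,dk=1,&\int s\,d\pi&=\int\frac w{1-J}\,dk,\\
\int R\,d\pi&=\int w\,(1-J)\,d\hG,&\int sR\,d\pi&=\int_{k\ne0}w\,d\hG .
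\end{align*}
Since $R$ is non-increasing and $\pi$ is a probability measure, Chebyshev's integral inequality gives $\int sR\,d\pi\le\int s\,d\pi\int R\,d\pi$. This is~\eqref{eq:IR}.
\end{proof}

\section{Infinite-volume Gibbs states}\label{sec:gibbs}

\subsection{Mirror positivity}
Here we prove Proposition~\ref{prop:RP}. Fix $0<\beta<\infty$. The matrix $W$ has positive entries. It is invertible, as its eigenvalues are $q-1+e^{-\beta}$ and $e^{-\beta}-1$.

\begin{lemma}\label{lem:cont}
A Gibbs state is determined by its marginal on $\{0\le x_1\le1\}$.
\end{lemma}

\begin{proof}
Let $S:=\{j\le x_1\le n\}$ with $j<n$. By symmetry and induction, it suffices to show that the marginal on $S$ determines the marginal on $\{j\le x_1\le n+1\}$. Let $A\subset\{x_1=n\}$ be finite and let $\tau,\tau'\in[q]^A$. The Gibbs property gives, for every bounded function $F$ of $f|_{S\setminus A}$,
\[
\E\big[F\,\1_{\{f|_A=\tau'\}}\big]=\E\Big[F\,\1_{\{f|_A=\tau\}}\,B\prod_{v\in A}\frac{W(\tau'_v,f(v+e_1))}{W(\tau_v,f(v+e_1))}\Big].
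\]
Here $B>0$ is the ratio of the weights of all other edges meeting $A$. These edges lie within $S$, so $B$ is a function of $f|_{S\setminus A}$. Hence the marginal on $S$ determines the conditional expectation of the displayed product given $f|_S$, on the event $\{f|_A=\tau\}$. Since $W$ is invertible, these products span all functions of $f|_{A+e_1}$ as $\tau'$ varies. Thus the conditional law of $f|_{A+e_1}$ given $f|_S$ is determined, for every finite $A$.
\end{proof}

Let $\mu$ be a Gibbs state invariant under $N\Z^d$, let $n$ be a positive multiple of $N$, and let $\alpha\in\{e_1,e_1-e_2\}$. Consider the slabs $S_j:=\{jn\le\alpha\cdot x\le(j+1)n\}$, whose walls are mirrors. The \emph{folding} $\nu$ of $\mu$ is defined as follows. Its marginal on $S_0$ is that of $\mu$. Its marginals on consecutive slabs are reflections of one another in their common wall. The slabs are joined as a Markov chain, so that the two sides of any wall are conditionally independent given the wall. This is consistent because a reflection fixes its mirror pointwise.

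The measure $\nu$ is periodic. It is reflection positive in $\{\alpha\cdot x=0\}$, since the two sides are conditionally independent with reflected laws.

\begin{lemma}\label{lem:fold}
The folding $\nu$ is a Gibbs state.
\end{lemma}

\begin{proof}
By the variational principle, it suffices to show that $e(\nu)=e(\mu)$ and $h(\nu)\ge h(\mu)$. On $S_j$, the measure $\nu$ agrees with an image $\mu_j$ of $\mu$ under an automorphism. The measure $\mu_j$ is $N\Z^d$-invariant and has the same $e$ and $h$ as $\mu$. Every edge lies within a slab, and the width of a slab is a multiple of $N$. Counting edges inside walls with weight $\frac12$ in each of their two slabs, we get $e(\nu)=e(\mu)$.

Choose a translation-invariant total order with $x\prec y$ whenever $\alpha\cdot x<\alpha\cdot y$. If $jn<\alpha\cdot x\le(j+1)n$, then the whole wall $\{\alpha\cdot y=jn\}$ precedes $x$. By the Markov property,
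\[
\Ent_\nu\big(f(x)\mid f(y):y\prec x\big)=\Ent_{\mu_j}\big(f(x)\mid f(y):y\prec x,\ y\in S_j\big)\ge\Ent_{\mu_j}\big(f(x)\mid f(y):y\prec x\big).
\]
Such $x$ are equidistributed modulo $N\Z^d$, so the right side averages to $h(\mu_j)=h(\mu)$. Averaging also over $j$ gives $h(\nu)\ge h(\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RP}]
Let $\mu$ be a periodic Gibbs state. Its folding with $\alpha=e_1$ is a Gibbs state which agrees with $\mu$ on $\{0\le x_1\le1\}$. By Lemma~\ref{lem:cont}, the two are equal, so $\mu$ is reflection positive in $\{x_1=0\}$. Applying this to the images of $\mu$ under automorphisms shows that $\mu$ is reflection positive in all coordinate mirrors. Composing reflections in parallel mirrors, we conclude that \emph{every periodic Gibbs state is $2\Z^d$-invariant}.

Now let $\nu_n$ be the folding of $\mu$ with $\alpha=e_1-e_2$ and even width $n$. It is a periodic Gibbs state, and so it too is $2\Z^d$-invariant. For large $n$, any given finite set can be moved into $S_0$ by an element of $2\Z^d$, and $\nu_n$ and $\mu$ then have the same marginal on that set. Thus $\nu_n\to\mu$, and $\mu$ is reflection positive in $\{x_1=x_2\}$. The other diagonal mirrors follow by applying automorphisms.
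\end{proof}

\subsection{Absence of symmetry breaking}
Here we prove Theorem~\ref{thm:all}(b). Let $f$ be a proper coloring and let $a\ne b$. An \emph{$\{a,b\}$-chain} is a connected component of the subgraph induced by $f^{-1}(\{a,b\})$. It has \emph{type $(a,b)$} if its even vertices have color $a$ and its odd vertices have color $b$, and type $(b,a)$ otherwise. Exchanging $a$ and $b$ on a chain keeps the coloring proper. In a Gibbs state, a given finite set is therefore equally likely to be a chain of either type.

\begin{proof}[Proof of Theorem~\ref{thm:all}(b)]
Let $\mathcal M$ be the compact set of even-invariant maximal-entropy Gibbs states. Choose $\mu\in\mathcal M$ maximizing $\|M\|^2$, and write $M_a:=M_a(\mu)$.

\smallskip
\emph{Step 1: if $M_a\ge M_b$, then almost surely there is no infinite chain of type $(b,a)$.} Let $f'$ be obtained from $f$ by exchanging $a$ and $b$ on all such chains. The restriction of $f$ to a box can be recovered from that of $f'$ together with the values of $f$ on the boundary of the box. Indeed, within the box, the $\{a,b\}$-components which avoid the boundary are unchanged. So the law of $f'$ has entropy at least $h(\mu)$, and belongs to $\mathcal M$. If such chains occur with positive probability, the exchange raises $M_a$ and lowers $M_b$ by the same positive amount. This increases $\|M\|^2$, a contradiction.

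\smallskip
\emph{Step 2: a counting identity.} Label the colors so that $M_1\ge\dots\ge M_q$. For $a<b$, let $\Gamma_{ab}$ be the union of the infinite chains of type $(a,b)$. Let $V_{ab}$ and $E_{ab}$ be its expected numbers of vertices and edges per even vertex of $\Z^d$. Finite chains of the two types cancel, so Step~1 gives
\[
V_{ab}=M_a-M_b,\qquad E_{ab}=\sum_{v\sim0}\big[\mu(f(0)=a,f(v)=b)-\mu(f(0)=b,f(v)=a)\big].
\]
The last expression is antisymmetric in $a$ and $b$, and its sum over all $b$ is $2dM_a$. Hence $\sum_{a<b}(M_a-M_b)E_{ab}=2d\|M\|^2$. Also $\sum_{a<b}(M_a-M_b)^2=q\|M\|^2$, since $\sum_aM_a=0$. Therefore
\begin{equation}\label{eq:count}
\sum_{a<b}(M_a-M_b)(E_{ab}-V_{ab})=(2d-q)\|M\|^2\le0 .
\end{equation}
In a finite graph, the number of edges minus the number of vertices equals the cycle rank minus the number of components. Every component of $\Gamma_{ab}$ in a box meets the boundary of the box. It follows that $E_{ab}\ge V_{ab}$. The inequality is strict if some unit square lies in $\Gamma_{ab}$ with positive probability, as is seen by considering disjoint even translates of that square.

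\smallskip
\emph{Step 3: $M=0$.} Otherwise $V_{1q}>0$, so some edge $\{x,y\}$, with $x$ even, lies in $\Gamma_{1q}$ with positive probability. Complete it to a unit square $x,y,x',y'$, with $x'$ even. On this event, $c:=f(x')\ne q$. If $c\ne1$, exchange the colors on the $\{1,c\}$-chain of $x'$. It has type $(c,1)$, and is finite by Step~1. Now $x'$ has color $1$, and $c':=f(y')\ne1$. If $c'\ne q$, exchange the colors on the $\{c',q\}$-chain of $y'$. It has type $(q,c')$, and is again finite. Here Step~1 still applies, because the Gibbs property makes the law of a finite proper recoloring absolutely continuous with respect to $\mu$.

Neither exchange alters an even vertex of color $1$ or an odd vertex of color $q$. Thus the whole square ends up in $\Gamma_{1q}$, and by absolute continuity this event has positive $\mu$-probability. Then $E_{1q}>V_{1q}$, contradicting~\eqref{eq:count}.

\smallskip
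\emph{Step 4: conclusion.} We have shown that $M=0$ throughout $\mathcal M$. Every element of $\mathcal M$ is thus a maximizer, and by Step~1 it has no infinite chains of any type. The same holds for any periodic maximal-entropy Gibbs state, since the average of its finitely many even translates lies in $\mathcal M$. In such a state, exchanging $a$ and $b$ on all $\{a,b\}$-chains which meet a given finite set is an involution that changes finitely many vertices. By the Gibbs property it preserves the measure, and on the given set it acts as the transposition of $a$ and $b$. The state is therefore invariant under all permutations of the colors.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADC} M. Aizenman and H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. \textbf{194} (2021).
\bibitem{BGJ} J. R. Banavar, G. S. Grest and D. Jasnow, \emph{Ordering and phase transitions in antiferromagnetic Potts models}, Phys. Rev. Lett. \textbf{45} (1980).
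\bibitem{BK} A. N. Berker and L. P. Kadanoff, \emph{Ground-state entropy and algebraic order at low temperatures}, J. Phys. A \textbf{13} (1980).
\bibitem{CWNSK} N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, \emph{Establishing N\'eel order in the square-lattice antiferromagnetic Heisenberg model: a bootstrap proof}, arXiv:2611.03241.
\bibitem{FS} O. N. Feldheim and Y. Spinka, \emph{Long-range order in the 3-state antiferromagnetic Potts model in high dimensions}, J. Eur. Math. Soc. \textbf{21} (2019).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976).
\bibitem{GKRS} D. Galvin, J. Kahn, D. Randall and G. B. Sorkin, \emph{Phase coexistence and torpid mixing in the 3-coloring model on $\Z^d$}, SIAM J. Discrete Math. \textbf{29} (2015).
\bibitem{G} H.-O. Georgii, \emph{Gibbs measures and phase transitions}, 2nd ed., de Gruyter, 2011.
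\bibitem{GB} M. L. Glasser and J. Boersma, \emph{Exact values for the cubic lattice Green functions}, J. Phys. A \textbf{33} (2000).
\bibitem{GMP} L. A. Goldberg, R. Martin and M. Paterson, \emph{Strong spatial mixing with fewer colors for lattice graphs}, SIAM J. Comput. \textbf{35} (2005).
\bibitem{HP} D. Hadas and R. Peled, \emph{On the critical fugacity of the hard-core model on regular bipartite graphs}, arXiv:2603.27144.
\bibitem{KLS} T. Kennedy, E. H. Lieb and B. S. Shastry, \emph{Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets}, J. Stat. Phys. \textbf{53} (1988).
\bibitem{K} R. Koteck\'y, \emph{Long-range order for antiferromagnetic Potts models}, Phys. Rev. B \textbf{31} (1985).
\bibitem{KSS} R. Koteck\'y, A. D. Sokal and J. M. Swart, \emph{Entropy-driven phase transition in low-temperature antiferromagnetic Potts models}, Comm. Math. Phys. \textbf{330} (2014).
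\bibitem{MMS} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. \textbf{17} (1977).
\bibitem{Mo} E. W. Montroll, \emph{Random walks in multidimensional spaces, especially on periodic lattices}, J. Soc. Indust. Appl. Math. \textbf{4} (1956).
\bibitem{P} R. Peled, \emph{High-dimensional Lipschitz functions are typically flat}, Ann. Probab. \textbf{45} (2017).
\bibitem{PS} R. Peled and Y. Spinka, \emph{Rigidity of proper colorings of $\Z^d$}, Invent. Math. \textbf{232} (2023); arXiv:1808.03597.
\bibitem{Q} Z. Qiu, \emph{Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$}, arXiv:2611.35889.
\bibitem{R} D. Ruelle, \emph{Thermodynamic formalism}, 2nd ed., Cambridge University Press, 2004.
\bibitem{Sz} B. Szegedy, \emph{An information theoretic approach to Sidorenko's conjecture}, arXiv:1406.6738.
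\bibitem{WSK} J.-S. Wang, R. H. Swendsen and R. Koteck\'y, \emph{Antiferromagnetic Potts models}, Phys. Rev. Lett. \textbf{63} (1989).
\bibitem{W} G. N. Watson, \emph{Three triple integrals}, Quart. J. Math. \textbf{10} (1939).
\bibitem{YO} C. Yamaguchi and Y. Okabe, \emph{Three-dimensional antiferromagnetic $q$-state Potts models: application of the Wang--Landau algorithm}, J. Phys. A \textbf{34} (2001).
\end{thebibliography}

\end{document}
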